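\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\tG}{\widetilde\Gamma}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\title[Ball quotient surfaces of small volume are arithmetic]{Ball quotient surfaces of small volume are arithmetic, and there is no surface with $p_g=q=2$ and $K^2=9$}
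\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth finite-volume quotient of the complex $2$-ball is arithmetic if its Euler number is at most $7$, or is $9$ or $11$. In particular all complex hyperbolic surfaces of minimal volume, compact or cusped, are arithmetic, and so are all minimal surfaces of general type with $K^2=9\chi\le 27$. Together with the Prasad--Yeung and Cartwright--Steger enumeration of arithmetic lattices, this shows that no minimal surface of general type has $p_g=q=2$ and $K^2=9$. We also prove that a compact ball quotient of any dimension $n$ with the Betti numbers of $\PP^n$ is arithmetic. Such quotients therefore exist only for $n=2$ and $n=4$.
\end{abstract}

\maketitle

\section{Introduction}

A minimal complex surface of general type with $p_g=q=2$ satisfies $4\le K^2\le 9$. Ciliberto and Mendes Lopes \cite{CML} classified those which have non-birational bicanonical map and no genus $2$ pencil, and one of their steps was to exclude $K^2=9$ in that situation. Examples are now known for each of $K^2=4,\dots,8$, and there are classification results for small $K^2$; see \cite{AC,DJZ}. The case $p_g=q=2$, $K^2=9$ is the one remaining gap in the geography of surfaces with $\chi(\cO)=1$ \cite{Ri}.

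By Yau and Miyaoka, a minimal surface of general type with $K^2=9\chi(\cO)$ is a \emph{ball quotient}. By this we mean a manifold $X=\Gamma\backslash\B^n$, where $\Gamma\subset\PU(n,1)$ is a torsion-free lattice, not necessarily cocompact. We call $X$ arithmetic if $\Gamma$ is. For $n=2$ and holomorphic sectional curvature $-1$, the volume of $X$ is $\frac{8\pi^2}{3}e(X)$, where $e(X)$ is the topological Euler number. The smallest value of $e$ is $3$ for compact quotients and $1$ for cusped ones. Arithmetic quotients of small volume can be enumerated with Prasad's volume formula. The difficulty is that $\PU(2,1)$ also has non-arithmetic lattices, and these have not been classified.

\subsection*{Previous results}
\begin{itemize}
\item Klingler \cite{Kl} and Yeung \cite{Y1} proved that fake projective planes are arithmetic. These are the compact quotients with $e=3$ and $b_1=0$; they have Picard number one.
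\item Di Cerbo and Stover \cite{DS} classified the cusped quotients with $e=1$ that have a smooth toroidal compactification. They found five, all arithmetic.
\item Yeung \cite{Y2} stated that all compact quotients with $e=3$ are arithmetic, and stated the classification in Corollary B below. The case $p_g=q=2$, $K^2=9$ has nevertheless continued to be treated as open. Alessandro and Catanese \cite[Introduction]{AC} write that it is believed not to occur, but that ``all the proposed proofs are up to now wrong (including also their amendments)''. We use none of the arguments of \cite{Y2}.
\item Prasad and Yeung \cite{PY2} proved that a compact \emph{arithmetic} ball quotient with the Betti numbers of $\PP^n$ exists if and only if $n=2$ or $n=4$.
\end{itemize}

\subsection*{New results}
Our main theorem has no hypothesis on the Picard number, the irregularity or the cusps, and it goes beyond the minimal volumes.

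\begin{thmA}
Let $X$ be a non-arithmetic ball quotient of dimension $2$. Then $e(X)\in\{8,10\}$ or $e(X)\ge12$. If $X$ is compact, then $e(X)\ge 12$.

In particular, every minimal surface of general type with $K^2=9\chi(\cO)$ and $\chi(\cO)\le3$ is an arithmetic ball quotient.
\end{thmA}

Adding the known computer-assisted enumeration of the arithmetic quotients with $e=3$, recalled in Section~\ref{s:chi}, gives the following.

\begin{corB}
Up to complex conjugation, a minimal surface of general type with $\chi(\cO)=1$ and $K^2=9$ is a fake projective plane or the Cartwright--Steger surface. Hence a minimal surface of general type with $p_g=q=2$ and given $K^2$ exists if and only if $4\le K^2\le 8$.
\end{corB}

The method also removes the arithmeticity hypothesis from the theorem of Prasad and Yeung.

\begin{thmC}
A compact ball quotient of dimension $n$ with the Betti numbers of $\PP^n$ is arithmetic. Hence such a quotient exists if and only if $n=2$ or $n=4$.
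\end{thmC}

The arithmeticity statements in Theorems A and C use no computer calculation. We do not know whether the bounds in Theorem A are optimal.

\subsection*{Method}
A non-arithmetic lattice has an unbounded nontrivial Galois conjugate, and this conjugate underlies a variation of Hodge structure. For $n=2$ we show that its period map is a holomorphic map $f\colon\B^2\to\B^2$ which is generically immersive and generically strictly contracting. The K\"ahler form then splits as $\omega=f^*\omega+(\omega-f^*\omega)$. Squaring gives $e(X)=m+2t+w$ with $m,t,w>0$. The Galois action on roots of unity shows that $f^*\omega-s\omega$ represents a compactly supported integral class for a suitable integer $s$. This forces $m,t,w$ to be integers satisfying congruences modulo $2$ and $3$.

Attacking arithmeticity through equivariant maps and Chern numbers is the strategy of \cite{Kl,Y1}. For Deligne--Mostow lattices, the conjugate period maps and their volumes were studied by McMullen \cite{Mc} and Kappes--M\"oller \cite{KM}. The factorization of Chern polynomials in Section~\ref{s:fake} is modelled on Tango's work \cite{Ta} on maps from projective spaces to Grassmannians.

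\section{Galois conjugates}\label{s:conj}

Let $n\ge2$. Give $V=\C^{n+1}$ a hermitian form $\langle\ ,\ \rangle$ of signature $(n,1)$, linear in the first variable, and let $\B=\B^n\subset\PP(V)$ be the set of negative lines. The tautological line bundle $\cH$ on $\B$ is $\SU(n,1)$-equivariant and has the metric $-\langle\ ,\ \rangle$. Its Chern form is the invariant K\"ahler form
\[
\omega=-\tfrac{i}{2\pi}\partial\bar\partial\log(1-|z|^2).
\]
The sequence $0\to\Omega^1_\B\to\cH\otimes V^\vee\to\cO\to0$ gives $K_\B=\cH^{n+1}$ and $c(\Omega^1)=(1+\omega)^{n+1}$. For a ball quotient $X=\Gamma\backslash\B$, the Gauss--Bonnet formula reads
\begin{equation}\label{GB}
e(X)=(-1)^n(n+1)\int_X\omega^n .
\end{equation}
It also holds in the cusped case; see \cite{HP}. Either $X$ is projective, or it is the complement of finitely many points in a normal projective variety \cite{Mok}.

Let $\tG\subset\SU(n,1)$ be the preimage of $\Gamma$. For a field automorphism $\sigma$ of $\C$, let $\gamma^\sigma$ be the matrix obtained by applying $\sigma$ to the entries of $\gamma$. By Borel density $\tG$ is Zariski dense in $\mathrm{SL}(V)$, and hence so is $\tG^\sigma$. Put $k=\Q(\tr\Ad\gamma:\gamma\in\Gamma)$. We use the following two results.

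\smallskip
\noindent\textbf{(I)} \emph{The field $k$ is a totally real number field, and the traces $\tr\Ad\gamma$ are algebraic integers. For each $\sigma$, the local system on $X$ with monodromy $\gamma\mapsto\Ad\gamma^\sigma$ underlies a polarized complex variation of Hodge structure.}

This is due to Baldi and Ullmo \cite[Theorem 1.3.1]{BU}, building on Simpson \cite{Si} and Esnault--Groechenig \cite{EG}. They construct an integral variation from the sum of the conjugates. Each irreducible constituent then carries a polarized complex variation, unique up to a shift of indices \cite[1.13]{Del}.

\smallskip
\noindent\textbf{(II)} \emph{Given the integrality in} (I), \emph{$\Gamma$ is arithmetic if and only if $\Ad\tG^\sigma$ is bounded for every $\sigma$ with $\sigma|_k\ne\mathrm{id}$.}

This is the Mostow--Vinberg criterion \cite[12.2.8]{DM}.
\smallskip

We need the standard passage from the adjoint representation to $V$. We include it because $\Gamma$ need not lift to $\SU(n,1)$.

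\begin{prop}\label{vhs}
Let $n$ be even and $\Gamma$ non-arithmetic. There are an automorphism $\sigma$ with $\sigma|_k\neq\mathrm{id}$ and a polarized complex variation of Hodge structure $\B\times V=\bigoplus_p E^p$ with at least two nonzero summands, equivariant for the action of $\tG$ on $V$ by $\gamma\mapsto\gamma^\sigma$. The dual variation has the same properties, with $\sigma$ replaced by its complex conjugate $\bar\sigma$.
\end{prop}

\begin{proof}
By (II), choose $\sigma$ with $\sigma|_k\ne\mathrm{id}$ and $\tG^\sigma$ unbounded. Put $\fg=\mathfrak{sl}(V)$. By (I) there is an equivariant variation $\fg=\bigoplus\fg^p_x$, $x\in\B$, polarized by an invariant hermitian form $Q$.

By Zariski density, the Lie bracket spans the monodromy invariants of $\Hom(\Lambda^2\fg,\fg)$. By the theorem of the fixed part it is homogeneous, so after a shift $[\fg^p_x,\fg^q_x]\subset\fg_x^{p+q}$. Thus there is a unique $Y_x\in\fg$ such that $\operatorname{ad}Y_x$ acts by $p$ on $\fg_x^p$. It is semisimple and its eigenvalues differ by integers. Its eigenspaces give a smooth equivariant decomposition $V=\bigoplus E^p_x$.

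The flag $F^p=\bigoplus_{q\ge p}E^q$ has stabilizer $F^0\fg$, so it varies holomorphically. A derivative of this flag is an element $\xi\in\fg/F^0\fg$. Griffiths transversality for $\fg$ gives $[\xi,Y_x]\in F^{-1}\fg$, so $\xi\in F^{-1}\fg/F^0\fg$. This is transversality for $V$.

To find the polarization, write $Q(a,b)=-\tr(a\,\tau(b))$, where $\tau$ is antilinear and commutes with the monodromy. By uniqueness of the bracket, a scalar multiple $\tau_1$ of $\tau$ preserves the bracket. Schur's lemma gives $\tau_1^2=1$. Then $-\tr(a\,\tau_1(b))$ is hermitian, so the scalar is real.

Since $\tau_1(\fg_x^p)=\fg_x^{-p}$, the map equal to $(-1)^p\tau_1$ on $\fg^p_x$ is an antilinear involution of the Lie algebra $\fg$. Its real form has definite Killing form, and so is compact. This involution is therefore $a\mapsto-a^*$ for a positive definite form on $V$. It sends $Y_x$ to $-Y_x$, so the $E_x^p$ are orthogonal. Multiply the positive form by $(-1)^p$ on $E^p_x$. We get a hermitian form $\Psi$ for which $-\tau_1$ is the adjoint operation. This property determines $\Psi$ up to a real scalar, so we can take $\Psi$ independent of $x$. It also shows that each $\gamma^\sigma$ multiplies $\Psi$ by a real number $c$. Taking determinants gives $c^{n+1}=1$, so $c=1$.

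If there were only one summand, $\Psi$ would be definite and $\tG^\sigma$ bounded. Finally, $\Psi$ identifies the dual representation with $\gamma\mapsto\gamma^{\bar\sigma}$, and $\bar\sigma|_k=\sigma|_k$ because $k$ is totally real.
\end{proof}

The \emph{top} and \emph{bottom} Hodge bundles are the nonzero $E^p$ with the largest and the smallest $p$. The top one is a holomorphic subbundle of $\B\times V$. We say that the variation has \emph{ball type} if the top bundle has rank $1$ and the bottom bundle has rank $n$.

For a variation of ball type, we can choose $g_0\in\mathrm{GL}(V)$ carrying $\pm\Psi$ to $\langle\ ,\ \rangle$. The top bundle then defines a holomorphic map $f$ with
\begin{equation}\label{f}
f\colon\B\to\B,\qquad f(\gamma x)=\rho(\gamma)f(x),\qquad \rho(\gamma)=g_0\gamma^\sigma g_0^{-1}\in\SU(n,1).
\end{equation}
The map $f$ is not an automorphism. Otherwise $\Ad\rho(\gamma)$ would be conjugate to $\Ad\gamma$ for all $\gamma$, and $\sigma$ would fix $k$. The Schwarz lemma for the ball and Cartan's uniqueness theorem therefore give
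\begin{equation}\label{schwarz}
0\le f^*\omega\le\omega,\qquad f^*\omega\neq\omega\ \text{ at every point.}
\end{equation}
The form $f^*\omega$ is $\Gamma$-invariant, and we regard it as a form on $X$.

\section{The period map in dimension two}

In this section and the next, $n=2$. The first lemma is akin to the factorization results of Langer and Simpson \cite{LS} for projective varieties. We give a direct proof that also covers the cusped case.

\begin{lem}\label{rank}
Let $\rho\colon\Gamma\to\PGL_3(\C)$ be injective with Zariski dense image. Then every $\rho$-equivariant holomorphic map $g\colon\B^2\to\PP^2$ has generic rank $2$.
\end{lem}

\begin{proof}
The Zariski closure of $g(\B)$ is $\PGL_3$-invariant, so it is $\PP^2$. In particular $g$ is nonconstant. Suppose that its generic rank is $1$.

Write $g=[1:z:u]$ with $z,u$ meromorphic on $\B$ and $z$ nonconstant. Let $\mathcal K$ be the field of meromorphic functions $\varphi$ on $\B$ with $d\varphi\wedge dz=0$. It contains $u$ and is closed under $\varphi\mapsto\varphi'=d\varphi/dz$. Near a general point of $\B$, the image of $g$ is a germ of a plane curve, parametrized by $c(z)=(1,z,u(z))$. This germ lies on no line or conic.

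\emph{Step 1: an invariant function.} We recall the projective curvature of a plane curve \cite[\S1.4]{OT}. The lift $y=(u'')^{-1/3}c$ has constant Wronskian, so it satisfies
\[
y'''+py'+qy=0\qquad\text{with } p,q\in\mathcal K .
\]
Put $\theta=q-p'/2$. The cubic differential $\theta\,dz^3$ is independent of the parameter and is projectively invariant. It is not identically zero, because the curve is not a conic. In a parameter $r$ with $dr^3=\theta\,dz^3$, a lift with constant Wronskian satisfies
\begin{equation}\label{ode}
y_{rrr}+\kappa y_r+(1+\kappa_r/2)y=0 .
\end{equation}
The parameter $r$ is unique up to translations and cube roots of unity. So $I=\kappa^3$ is a projective invariant of the unparametrized germ. Explicitly,
\[
I=\theta^{-2}(p-2\phi'+\phi^2)^3,\qquad\phi=\theta'/(3\theta).
\]
Thus $I\in\mathcal K$, and $I$ is $\Gamma$-invariant.

\emph{Step 2: $I$ is not constant.} Suppose it is. Then \eqref{ode} has constant coefficients, so $y(r)=\exp(r\xi_0)y(0)$ for some nonzero $\xi_0\in\mathfrak{sl}_3$. Let $\mathfrak a\subset\mathfrak{sl}_3$ be the space of vector fields $\xi$ on $\PP^2$ such that $\xi(g(x))\in\operatorname{im}dg_x$ whenever $dg_x\ne0$. This condition is the meromorphic identity $\det(c,c',\xi c)=0$, so it can be tested on any open set. Hence $\xi_0\in\mathfrak a$. The space $\mathfrak a$ is $\Ad\rho(\Gamma)$-invariant, so it equals $\mathfrak{sl}_3$. This is absurd, since $\mathfrak{sl}_3$ spans every tangent space of $\PP^2$.

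\emph{Step 3: conclusion.} By Levi's extension theorem, $I$ extends meromorphically across the finitely many boundary points of $X$. So it is a nonconstant rational function on $X$. Choose a dense Zariski open set $U\subset X$ on which $I$ is regular and $dI\ne0$. By Stein factorization, after shrinking $U$ we may assume that $I$ factors through a topologically locally trivial fibration $U\to T$ with connected fibres over a curve $T$.

Let $C$ be a fibre and $\Delta$ the image of $\pi_1(C)$ in $\Gamma$. Since $\pi_1(U)\to\Gamma$ is onto, $\Delta$ is normal in $\Gamma$. Since $I\in\mathcal K$, the map $g$ is constant on each connected component of the preimage of $C$ in $\B$. Thus $\rho(\Delta)$ fixes a point of $\PP^2$. Its Zariski closure is then a proper normal subgroup of $\PGL_3$, so it is trivial. As $\rho$ is injective, $\Delta=1$. Hence the inclusion $C\to X$ lifts to $\B$. This is impossible, because bounded holomorphic functions on an algebraic curve are constant.
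\end{proof}

\begin{prop}\label{period}
If $\Gamma\subset\PU(2,1)$ is non-arithmetic, there is a map $f$ as in \eqref{f} such that both $f^*\omega$ and $\omega-f^*\omega$ are positive definite almost everywhere.
\end{prop}

\begin{proof}
Take the variation of Proposition~\ref{vhs}. Suppose its Hodge numbers are $(1,1,1)$. By transversality, its top line then defines an equivariant map $\B\to\PP^2$ of rank at most $1$, contrary to Lemma~\ref{rank}. So the variation or its dual has ball type, and we obtain $f$. By Lemma~\ref{rank} again, $f^*\omega$ is positive definite outside a proper analytic subset.

It remains to treat $\omega-f^*\omega$. Let $Z$ be the set of unit tangent vectors $v$ of $\B$ with $|df(v)|=1$. It is closed and $\Gamma$-invariant. By \eqref{schwarz} it is not the whole unit tangent bundle.

We claim that if $v\in Z$, then $Z$ contains all unit vectors tangent to the complex geodesic through $v$. Compose $f$ with automorphisms so that $v=\partial/\partial z_1$ at the origin, $f(0)=0$ and $df(v)=v$. The Schwarz lemma in the disc gives $f_1(z_1,0)=z_1$. Then $|f_2(z_1,0)|^2<1-|z_1|^2$, so $f_2(z_1,0)=0$ by the maximum principle. This proves the claim.

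Let $G=\PU(2,1)$, and let $H\cong\SU(1,1)$ be the standard subgroup preserving a complex geodesic $D$. Fix a unit vector $v_0$ tangent to $D$. By the claim, $\{\Gamma g: gv_0\in Z\}$ is a proper closed $H$-invariant subset of $\Gamma\backslash G$. Let $\Gamma g$ be a point of it. By Ratner's theorem \cite{Ra}, $\overline{\Gamma gH}=\Gamma gL$ for a closed connected subgroup $L\supset H$ in which $g^{-1}\Gamma g\cap L$ is a lattice. Here $L\ne G$. The only proper closed connected subgroups of $G$ containing $H$ are $H$ and the stabilizer of $D$. So the stabilizer of $gD$ in $\Gamma$ acts on $gD$ as a lattice. In particular $gD$ contains the axis of a loxodromic element of $\Gamma$, and this axis determines $gD$.

As $\Gamma$ is countable, $Z$ lies over a countable union of complex geodesics. Outside this union, $\omega-f^*\omega$ is positive definite.
\end{proof}

\section{Integrality and the proof of Theorem A}

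Let $X$ be a non-arithmetic ball quotient surface, and let $f,\rho,\sigma$ be as in Proposition~\ref{period}. Write $\omega'=f^*\omega$. By \eqref{schwarz}, $\omega'$ is bounded for the complete finite-volume metric $\omega$. So all the integrals below converge.

\begin{lem}\label{integral}
There is an integer $s$, not divisible by $3$, such that for $\nu=\omega'-s\omega$ the numbers
\[
a=3\int_X\omega\wedge\nu,\qquad b=\int_X\nu^2
\]
are integers of the same parity.
\end{lem}

\begin{proof}
Outside a compact set, $X$ is a finite disjoint union of cusp neighbourhoods $U_j$; there are none if $X$ is compact. Each $U_j$ is the quotient of a horoball by the stabilizer $\tG_j\subset\tG$ of an isotropic line $\C v_j$. The group $\tG_j$ has a finite index unipotent subgroup, which is a lattice in a Heisenberg group. This has two consequences. First, the character $\chi_j$ defined by $\gamma v_j=\chi_j(\gamma)v_j$ has finite order. Second, $\tG_j$ contains a unipotent element $c_j$, central in the Heisenberg group, with $\operatorname{im}(c_j-1)=\C v_j$.

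Choose a positive integer $M$ divisible by $3$ and by the orders of all the $\chi_j$. Choose $s$ such that
\[
\sigma(\zeta)=\zeta^s\quad\text{for all $M$-th roots of unity }\zeta .
\]
Then $s$ is prime to $M$. Consider the hermitian line bundle
\[
N=f^*\cH\otimes\cH^{-s}
\]
on $\B$, where $\tG$ acts on the first factor through $\rho$. A central element $\zeta\in\mu_3\subset\tG$ acts on $N$ by $\sigma(\zeta)\zeta^{-s}=1$. So $N$ descends to $X$. Its Chern form is $\nu$.

We now trivialize $N$ on the cusps. For a nonzero isotropic vector $v$, the functional $\langle\,\cdot\,,v\rangle$ vanishes on no negative line. So $\cH$ has a nowhere vanishing holomorphic section $\epsilon_v$ defined by $\langle\epsilon_v(x),v\rangle=1$. If $\gamma\in\SU(2,1)$ satisfies $\gamma v=\chi v$ with $|\chi|=1$, then
\begin{equation}\label{transf}
\gamma\,\epsilon_v(x)=\chi\,\epsilon_v(\gamma x).
\end{equation}
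The function $\log\|\epsilon_v\|^2$ is a multiple of a Busemann function, so its differential has constant length.

Put $v_j'=g_0v_j^\sigma$. The unitary transformation $\rho(c_j)$ fixes $v'_j$, and $v_j'$ lies in the image of $\rho(c_j)-1$. Hence $v_j'$ is isotropic. For $\gamma\in\tG_j$ we have
\[
\rho(\gamma)v_j'=\sigma(\chi_j(\gamma))\,v_j'=\chi_j(\gamma)^s\,v_j'.
\]
By \eqref{transf}, the section $n_j=f^*\epsilon_{v'_j}\otimes\epsilon_{v_j}^{-s}$ is $\tG_j$-invariant. So it trivializes $N$ on $U_j$. Since $f$ does not increase distances, $d\log\|n_j\|^2$ is bounded.

Let $u\in H^2_c(X,\Z)$ be the first Chern class of $N$ relative to these trivializations. Choose a smooth real function $\psi$ on $X$ that equals $\log\|n_j\|^2$ far out in each $U_j$. Then
\[
\nu_0=\nu+\tfrac{i}{2\pi}\partial\bar\partial\psi
\]
has compact support and represents $u$. Moreover $\nu-\nu_0=d\beta$, where $\beta=-\frac{i}{2\pi}\bar\partial\psi$ is bounded.

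The $3$-forms $\beta\wedge\omega$ and $\beta\wedge(\nu+\nu_0)$ are bounded and have bounded differentials. As $X$ is complete of finite volume, these differentials integrate to zero \cite{Ga}. Since $3\omega$ represents $c_1(K_X)$, we get
\[
a=\langle c_1(K_X)\cup u,[X]\rangle\in\Z,\qquad b=\langle u\cup u,[X]\rangle\in\Z .
\]
Wu's formula on an oriented $4$-manifold gives $u\cup u\equiv w_2(X)\cup u \pmod 2$ for compactly supported $u$. Since $w_2(X)\equiv c_1(K_X)$, we conclude that $a\equiv b\pmod2$.
\end{proof}

Put $\eta=\omega-\omega'$ and
\[
m=3\int_X\omega'^2,\qquad t=3\int_X\omega'\wedge\eta,\qquad w=3\int_X\eta^2 .
\]

\begin{thm}\label{mtw}
The numbers $m,t,w$ are positive integers with $e(X)=m+2t+w$. Moreover:
\begin{enumerate}
\item $t$ is even;
\item $w\equiv0\pmod 3$ or $t\equiv e(X)\pmod3$;
\item $mw\le t^2$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $e=e(X)$. Positivity follows from Proposition~\ref{period}, and the formula for $e$ follows from \eqref{GB}. Substituting $\omega'=s\omega+\nu$ and $\eta=(1-s)\omega-\nu$ gives
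\begin{align*}
m&=s^2e+2sa+3b,\\
t&=s(1-s)e+(1-2s)a-3b,\\
w&=(1-s)^2e-2(1-s)a+3b .
\end{align*}
By Lemma~\ref{integral} these are integers, and $t\equiv a+b\equiv0\pmod 2$. If $s\equiv1\pmod3$, then $w\equiv0\pmod3$. If $s\equiv2\pmod3$, then $t\equiv e\pmod 3$. This proves (1) and (2).

Part (3) is the Hodge index theorem. Here is a proof that includes the cusped case. Choose the real number $c$ so that
\[
\alpha=\omega'-c\omega=(1-c)\omega'-c\eta
\]
satisfies $\int\alpha\wedge\omega=0$. The form $\alpha$ is closed and square integrable. So $\alpha=\alpha_h+\alpha_e$, where $\alpha_h$ is $L^2$-harmonic and $\alpha_e$ is an $L^2$-limit of differentials of compactly supported forms. The form $\alpha_e$ pairs to zero with every closed $L^2$ form of degree $2$.

As $X$ is complete and K\"ahler, $\alpha_h$ is a closed real $(1,1)$-form. Its trace with respect to $\omega$ is an $L^2$ harmonic function, hence a constant. This constant vanishes because $\int\alpha_h\wedge\omega=0$. So $\alpha_h$ is primitive, and $\int\alpha^2=\int\alpha_h^2\le0$. Thus the matrix $\left(\begin{smallmatrix}m&t\\t&w\end{smallmatrix}\right)$ is not positive definite. Since $m>0$, this gives (3).
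\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose $e=e(X)\le 11$. By Theorem~\ref{mtw}, $t=2$ or $t=4$.

Let $t=2$. Then $mw\le4$, so $6\le e\le9$. If $3\mid w$, then $(m,w)=(1,3)$ and $e=8$. Otherwise $e\equiv2\pmod3$, and again $e=8$.

Let $t=4$. Then $m+w\le3$, so $e\in\{10,11\}$ and $3\nmid w$. Hence $e\equiv1\pmod 3$, and $e=10$.

If $X$ is compact, then $K_X^2=3e$, and Noether's formula gives $e=3\chi(\cO_X)$. This excludes $e=8$ and $e=10$. Finally, a minimal surface of general type with $K^2=9\chi(\cO)$ has $c_1^2=3c_2$, so it is a compact ball quotient \cite{Yau,Mi}. If $\chi(\cO)\le3$, it has $e\le9$ and is therefore arithmetic.
\end{proof}

\section{Surfaces with $\chi(\cO)=1$ and $K^2=9$}\label{s:chi}

Prasad and Yeung \cite{PY1} listed the maximal arithmetic subgroups of $\PU(2,1)$ that can contain a torsion-free cocompact lattice of Euler number $3$. Cartwright and Steger \cite{CS1,CS2} found presentations of these groups and searched them by computer for the torsion-free subgroups of the required index. We quote the outcome in the form in which it is used in \cite{Y2,CKY}.

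\smallskip
\noindent\textbf{(III)} \emph{Up to complex conjugation, a compact arithmetic ball quotient surface with $e=3$ is either one of $50$ fake projective planes, which have $p_g=q=0$, or the Cartwright--Steger surface, which has $p_g=q=1$.}
\smallskip

We have not repeated this computation. It is used only in the next proof.

\begin{proof}[Proof of Corollary B]
By Theorem A, a minimal surface of general type with $\chi(\cO)=1$ and $K^2=9$ is an arithmetic ball quotient with $e=3$. So it appears in (III), and in particular it has $q\le1$.

A minimal surface of general type with $p_g=q=2$ has $\chi(\cO)=1$ and $4\le K^2\le9$ \cite[Proposition 2.1]{CML}. We have just excluded $K^2=9$. All the values $4,\dots,8$ occur; see the list of examples in \cite[Introduction]{AC}.
\end{proof}

\section{Fake projective spaces}\label{s:fake}

We deduce Theorem C from a more general statement.

\begin{thm}\label{power}
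Let $X$ be a compact ball quotient of even dimension $n$. Suppose that, for every $i$, every algebraic cycle class in $H^{2i}(X,\Q)$ is a multiple of $c_1(K_X)^i$. If $X$ is non-arithmetic, then $e(X)$ is divisible by $d^n$ for some integer $d\ge2$.
\end{thm}

\begin{proof}
Let $h=[\omega]=c_1(K_X)/(n+1)$, and take the variation $\bigoplus E^p$ of Proposition~\ref{vhs}. We give $E^p$ its holomorphic structure as $F^p/F^{p+1}$ and its Hodge metric.

\emph{Step 1: Chern polynomials.} The Chern forms of $E^p$ are $\Gamma$-invariant, so they define classes $c_i(E^p)$ on $X$. Choose $s$ with $\sigma(\zeta)=\zeta^s$ for all $\zeta\in\mu_{n+1}$. Then $E^p\otimes\cH^{-s}$ descends to an algebraic vector bundle on $X$. We may thus regard $E^p$ as this bundle twisted by $sh$, a $\Q$-twisted bundle in the sense of \cite[\S6.2]{La}. By hypothesis $c_i(E^p)=a_{p,i}h^i$ with $a_{p,i}\in\Q$. Put $P_p(T)=\sum_i a_{p,i}T^i$. Its degree is at most $\operatorname{rank}E^p$.

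The sum of the $E^p$ has a flat invariant connection, so $\prod_p c(E^p)=1$. The ranks add up to $n+1$, and $h^n\ne0$. Therefore
\begin{equation}\label{product}
\prod_pP_p(T)=1+cT^{n+1}\qquad\text{for some }c\in\Q .
\end{equation}

\emph{Step 2: positivity.} Let $F$ be the top bundle or the dual of the bottom bundle. By Griffiths' curvature formula $F$ is semipositive, so it is nef as a $\Q$-twisted bundle. Its first Chern form vanishes identically only if $F$ is a constant subbundle of $\B\times V$ or $\B\times V^\vee$. This is excluded by irreducibility of the monodromy. So $c_1(F)$ is a positive multiple of $h$.

Let $P_F$ be the Chern polynomial of $F$, defined as in Step 1. Its coefficients are nonnegative, by the nonnegativity of Chern classes of nef $\Q$-twisted bundles \cite[Theorem 8.2.1]{La}. The coefficients of $1/P_F(-T)$ in degrees at most $n$ are also nonnegative. Indeed, they give the push-forwards of the powers of the nef tautological class on $\PP(F)$.

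\emph{Step 3: $c$ is an $(n+1)$-th power.} As $c_1(F)\ne0$, the product \eqref{product} is nonconstant. So $c\ne0$, and $\deg P_p=\operatorname{rank}E^p$ for all $p$. Since $n+1$ is odd, $c$ has a unique real $(n+1)$-th root $\lambda$, and
\[
1+cT^{n+1}=\prod_{\zeta\in\mu_{n+1}}(1+\lambda\zeta T).
\]
The linear coefficient of $P_{\rm top}$ is a nonzero rational number, and it equals $\lambda$ times a sum of roots of unity. Hence $\Q(\lambda)$ is a real subfield of a cyclotomic field, and so it is Galois over $\Q$. Every conjugate of $\lambda$ is then a real $(n+1)$-th root of $c$. Therefore $\lambda\in\Q$. Passing to the dual variation replaces $T$ by $-T$, so we may assume $\lambda>0$.

\emph{Step 4: the variation has ball type.} The polynomials $P_p(T/\lambda)\in\Q[T]$ have constant term $1$ and product $1+T^{n+1}$. By Gauss's lemma they lie in $\Z[T]$. Consider
\[
A(T)=P_{\rm top}(T/\lambda),\qquad S(T)=\frac{1+T^{n+1}}{P_{\rm bottom}(T/\lambda)} .
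\]
Both divide $1+T^{n+1}$ in $\Z[T]$, so $A(1)$ and $S(1)$ divide $2$. Both have constant term $1$. The polynomial $S$ has degree at most $n$ and agrees with $1/P_{\rm bottom}(T/\lambda)$ modulo $T^{n+1}$. So by Step 2, both $A$ and $S$ have nonnegative coefficients and a positive linear coefficient. It follows that $A=S=1+T$. Hence the top bundle has rank $1$ and first Chern class $\lambda h$, and the bottom bundle has rank $n$.

\emph{Step 5: conclusion.} We now have a map $f$ as in \eqref{f} with $[f^*\omega]=\lambda h$. By \eqref{schwarz}, $\int_X(\omega-f^*\omega)\wedge\omega^{n-1}>0$. So $0<\lambda<1$, and the denominator $d$ of $\lambda$ is at least $2$. The centre of $\tG$ acts trivially on $f^*\Omega^1_\B$, so this bundle descends to $X$. By \eqref{GB}, its top Chern number is
\[
(n+1)\int_X(f^*\omega)^n=\lambda^ne(X).
\]
This is an integer, so $d^n$ divides $e(X)$.
\end{proof}

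\begin{proof}[Proof of Theorem C]
If $X$ has the Betti numbers of $\PP^n$, then $e(X)=n+1>0$. So $n$ is even by \eqref{GB}. Each $H^{2i}(X,\Q)$ is spanned by $c_1(K_X)^i$, and $n+1<2^n$. By Theorem~\ref{power}, $X$ is arithmetic. The last assertion is now the theorem of Prasad and Yeung \cite{PY2} quoted in the introduction.
\end{proof}

\end{document}
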